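\documentclass[10pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\MM}{\mathbb M}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\Rs}{\mathcal R}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\rr}{\mathbf r}
\newcommand{\sA}{\mathsf A}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sI}{\mathsf I}
\newcommand{\sq}{\mathsf q}
\newcommand{\se}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
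\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Supp}{supp}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textbf{#1.}\par\nobreak\smallskip}

\title{Global existence and nonuniqueness for the inhomogeneous\\ Navier--Stokes equations with integrable density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Cauchy problem for the unforced inhomogeneous incompressible Navier--Stokes equations on $\TT^d$, $d\ge2$, for data with finite mass, finite energy and no vacuum. The solutions are global, attain the data strongly, and satisfy both the global and the local energy equality. Their velocity is continuous in $H^{d/2}$ at positive times. Unless the initial velocity is constant, there are infinitely many of them, even for smooth data.

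In two dimensions we determine the integrability of the density at which uniqueness is lost. For constant initial density, Leray's solution is the only one with density in $L\log L$. For every $\beta<1$ there are infinitely many solutions with the energy equality and density in $L\log^\beta L$.

The proofs use convex integration. All defects are represented by free streams of matter, which are converted into dense particles of negligible capacity.
\end{abstract}

\tableofcontents

\section{Introduction}

The physical requirements on the initial state of an inhomogeneous viscous fluid are finite mass and finite kinetic energy. The existence theory asks for more. Global weak solutions are constructed in \cite{Kaz,Sim,Lions} for bounded densities, and the extensions known to us assume higher integrability \cite{Des,FPV,AMS}. The obstacle is that a vanishing amount of very dense fluid can carry a finite amount of energy at no viscous cost. The convective term then need not pass to the limit.

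Li~\cite{Li} used such concentrations to construct nonunique solutions on $\TT^3$ with $\rho\in C_tL^p$, $p$ near one, and $u\in C_tH^s$, $s<3/2$. These solutions can leave the rest state and so violate the energy inequality. Li asks whether that inequality restores uniqueness. We show that it does not, in any dimension and for any nonconstant initial velocity, and that the local energy equality does not either. The same construction gives existence for merely integrable densities.

On $\TT^d=\RR^d/\mathbb Z^d$ the equations are
\begin{equation}\label{eq:INS}
\partial_t\rho+\D(\rho u)=0,\qquad
\partial_t(\rho u)+\D(\rho u\otimes u)+\nabla\Pi=\Delta u,\qquad \D u=0 .
\end{equation}
We call the data \emph{admissible} if $\rho_0\in L^1$, $\rho_0\ge\underline\rho$ for a constant $\underline\rho>0$, and $u_0$ lies in the closure $\mathcal H$ of the smooth divergence-free fields in $L^2(\rho_0\dd x)$. We put $M=\int\rho_0$ and $E_0=\frac12\int\rho_0|u_0|^2$.

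\begin{defin}[Weak solutions]\label{def:weak}
Let $0<T\le\infty$. A finite-energy solution on $[0,T)$ is a pair with
\[
\rho\in C([0,T);L^1),\qquad \inf\rho>0,\qquad \rho(0)=\rho_0,\qquad
\sqrt\rho\,u\in L^\infty_tL^2,\qquad \nabla u\in L^2_{t,x},
\]
which satisfies the first and third equations of \eqref{eq:INS} in distributions, and
\begin{equation}\label{eq:weak}
\iint\rho u\cdot\partial_t\varphi+(\rho u\otimes u-\nabla u):\nabla\varphi
=-\int\rho_0u_0\cdot\varphi(0)
\end{equation}
for all divergence-free $\varphi\in C_c^\infty([0,T)\times\TT^d)$. It is a Leray--Hopf solution if, for almost every $t$,
\begin{equation}\label{eq:energy}
\frac12\int\rho|u|^2(t)+\int_0^t\|\nabla u\|_{L^2}^2\le E_0 .
\end{equation}
\end{defin}

The condition $u_0\in\mathcal H$ is no restriction for existence. Projecting an arbitrary $u_0\in L^2(\rho_0\dd x)$ onto $\mathcal H$ leaves \eqref{eq:weak} unchanged and does not increase $E_0$.

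\subsection{Main results}

\begin{theo}[Existence and nonuniqueness]\label{thm:main}
Let $d\ge2$. For all admissible data there is a Leray--Hopf solution on $[0,\infty)$, with a pressure $\Pi$, which has the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\rho\ge\underline\rho/2$ and $\sqrt\rho\,u\in C([0,\infty);L^2)$, with initial value $\sqrt{\rho_0}\,u_0$. Equality holds in \eqref{eq:energy} for every $t$.
\item We have $u\in C((0,\infty);H^{d/2})$ and $\rho|u|^2u,\ \Pi,\ \Pi u\in C((0,\infty);L^1)$. In distributions,
\begin{equation}\label{eq:local}
\partial_t\frac{\rho|u|^2}2+\D\Bigl[\Bigl(\frac{\rho|u|^2}2+\Pi\Bigr)u\Bigr]
=\Delta\frac{|u|^2}2-|\nabla u|^2 .
\end{equation}
\end{enumerate}
If $u_0$ is not constant, there are infinitely many such solutions. In that case every global Leray--Hopf solution with the same data and density at least $\underline\rho$ is a limit of them in $L^\infty_tL^1\times L^2_t\dot H^1$. If the data are also smooth, infinitely many of them satisfy $u\in C([0,\infty);H^{d/2})$.
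\end{theo}

The theorem includes the plane, where uniqueness holds for densities bounded above and below \cite{HSWZ}. There we can say how little is needed to recover it.

\begin{theo}[The entropy threshold]\label{thm:plane}
Let $d=2$, $T<\infty$ and $\rho_0=1$, and let $u_0\in L^2$ be divergence-free.
\begin{enumerate}[label=(\alph*)]
\item The only finite-energy solution with $\int_0^T\!\int\rho\log\rho<\infty$ is $\rho=1$ together with Leray's solution of the homogeneous equations.
\item If $u_0$ is not constant and $0<\beta<1$, there are infinitely many solutions which satisfy (i) on $[0,T]$ and
\[
\sup_{0\le t\le T}\int\rho\log^\beta(e+\rho)<\infty .
\]
\end{enumerate}
\end{theo}

\begin{remark}[Regularity of the velocity]
For smooth data the velocities of Theorem~\ref{thm:main} lie in $C_tL^q$ for all $q<\infty$. Thus the Prodi--Serrin conditions do not select a solution either. The index $d/2$ is optimal. If $\rho_0=1$ and $u\in C_tH^s$ with $s>d/2$, then $u\in C_tW^{1,q}$ for some $q>d$. Hence $\rho=1$ by \cite{CC}, and $u$ is the unique strong solution of the homogeneous equations.
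\end{remark}

\begin{remark}[The transport equation]
Take $\rho_0=1$ and $u_0$ smooth and nonconstant. At most one of the solutions with $u\in C([0,\infty);H^{d/2})$ has $\rho\equiv1$. For any other one, and a suitable $0\le s\in C_c^\infty((1,2))$, the function $\rho(s(t))-1\ge-1$ is a nonzero $C_tL^1$ solution of the transport equation with velocity $s'(t)u(s(t))\in C_tW^{1,d}$ and zero datum. This proves \cite[Conjecture~1.4]{Huy}. A related example is indicated in \cite[Remark~1.2]{CS}.
\end{remark}

\begin{remark}[What is not proved]
Our densities are in general neither bounded nor renormalized. We do not decide whether renormalized solutions exist for every integrable density. Nor do we answer the other question of \cite{Li}, which concerns densities in $L^q$ with $q$ large.
\end{remark}

\subsection{Main ideas of the proof}

\subsubsection*{Streams}
An approximate solution is a smooth fluid together with streams $(a,V)$ of matter, each with density $a(t,x)\ge0$ and constant velocity $V$. Only the total mass, momentum and energy are balanced. One step concentrates one stream into particles and forces $u=V$ on them. Since points have zero $H^{d/2}$ capacity, this barely changes $u$. The errors lie below a small travelling wave, and a cloud with that profile turns them into new streams. The fluid density only increases, and no derivative bounds have to be propagated.

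\subsubsection*{Room in the energy inequality}
Each step dissipates a little energy, so we need a strict inequality at all positive times. Start from a limit $(\varrho,v)$ of solutions with truncated densities. Gradually release a fraction $1-\theta(t)$ of the mass into free flight, and let viscosity act through $\theta v$. The kinetic energy then decreases at the rate $\theta\|\nabla v\|^2_{L^2}$, while only $\theta^2\|\nabla v\|_{L^2}^2$ is dissipated. The difference pays for the construction.

\subsubsection*{The entropy threshold}
In the plane, a particle of mass $m$ compressed by a factor $4^{-N}$ and moving at speed $\omega$ dissipates about $\omega^2/N$. It contributes about $mN^\beta$ to the $L\log^\beta L$ integral. For a fixed stress $m\omega^2$, both are small if $1/m\ll N\ll m^{-1/\beta}$. This is possible exactly when $\beta<1$.

\subsection{Related work}

Nonunique Leray--Hopf solutions of the homogeneous equations in three dimensions are known with a force \cite{ABC} and for special singular data \cite{HWY,HQSZ}. They solve \eqref{eq:INS} with $\rho=1$. With constant density, uniqueness cannot fail in the plane or while a smooth solution exists.

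Convex integration for Sobolev transport began in \cite{MSz}, and moving concentrated profiles come from \cite{MS}. We take from \cite{Li} the exact transport of a positive profile by means of a local potential, the pointwise domination of errors by added density, and the use of nested cutoffs. Subsolutions with an energy gap go back to \cite{DLS,SW}, and cubic moments correct the energy flux in \cite{Ise,DLK}. The sharp Lebesgue exponents for transport are found in \cite{BCD,BCK,CS,Huy}. Their uniqueness theorems exclude the pair $(W^{1,d},L^1)$ at which we work. Lemma~\ref{lem:gather} is a logarithmic version of the asynchronous construction of Bru\`e, Colombo and Kumar \cite{BCK}, with added control of accelerations. The proof of Theorem~\ref{thm:plane}(a) combines the functional of \cite{CDL} with an endpoint form of the asymmetric estimate of \cite{BCD}.

\subsection{Organization of the paper}

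Section~\ref{sec:iteration} reduces Theorem~\ref{thm:main} to two propositions. After the preliminaries of Section~\ref{sec:tools}, they are proved in Sections~\ref{sec:step} and \ref{sec:initial}. Sections~\ref{sec:plane} and \ref{sec:unique} prove parts (b) and (a) of Theorem~\ref{thm:plane}.

\subsection{Notation}

A bar, as in $\bar F(t)$, denotes the spatial mean. The operator $\Delta^{-1}$ is applied after removing the mean. We write $\mathrm{Sym}_d$ for the symmetric matrices, ordered as quadratic forms, and $B_r$ for the ball of radius $r$ about the origin. Estimates of spatial norms are uniform in time unless stated otherwise.

\section{The iteration and proof of Theorem~\ref{thm:main}}\label{sec:iteration}

\subsection{The approximate system}

A \emph{flux} is a field $Y=(a,j,\Sigma,e,q)$ with values in $\RR\times\RR^d\times\mathrm{Sym}_d\times\RR\times\RR^d$. Put
\begin{gather*}
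\cD Y=(\partial_ta+\D j,\ \partial_tj+\D\Sigma,\ \partial_te+\D q),\qquad
\cV(u)=\bigl(0,\ \Delta u,\ \tfrac12\Delta|u|^2-|\nabla u|^2\bigr),\\
\mm(V)=\bigl(1,V,V\otimes V,\tfrac12|V|^2,\tfrac12|V|^2V\bigr),\qquad
\nn(u)=(0,0,\Id,0,u).
\end{gather*}
For divergence-free $u$, equations \eqref{eq:INS} and \eqref{eq:local} together read $\cD[\rho\mm(u)+\Pi\nn(u)]=\cV(u)$.

A \emph{stream} is a pair $(a,V)$ with $0\le a\in C_c^\infty((0,\infty)\times\TT^d)$ and $V\in\RR^d$. Its \emph{size} at time $t$ is $|\mm(V)|\,\bar a(t)$. A \emph{reservoir} is a pair $b=(b_0,b_1)$ of smooth functions of $t>0$ which have a positive lower bound on each $[t_0,\infty)$, $t_0>0$. Its flux is
\[
\rr(b)=b_0\mm(0)+b_1\mm(\mathbf e_1)+b_1\mm(-\mathbf e_1),\qquad\text{so that}\qquad
\cD\rr(b)=(b_0'+2b_1',\,0,\,b_1').
\]

\begin{defin}[Approximate solutions]
An approximate solution $Z$ consists of smooth fields $\rho>0$, $u$, $\Pi$ on $(0,\infty)\times\TT^d$, a reservoir $b$, and a locally finite family $\mathcal A$ of streams, such that $\D u=0$ and
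\begin{equation}\label{eq:approx}
\cD[Y_Z+\Pi\nn(u)]=\cV(u),\qquad
Y_Z=\rho\mm(u)+\rr(b)+\sum_{(a,V)\in\mathcal A}a\,\mm(V).
\end{equation}
\end{defin}

We write $Y_Z=(a_Z,j_Z,\Sigma_Z,e_Z,q_Z)$. Note that $\Sigma_Z\ge0$ and $\Tr\Sigma_Z=2e_Z$.

\subsection{The iteration}

\begin{prop}[Initial approximate solution]\label{prop:initial}
Let the data be admissible, with $u_0$ nonconstant. There is a pair $(\varrho,v)$ with $\varrho\in C([0,\infty);L^1)$, $\varrho(0)=\rho_0$, $\int\varrho=M$ and $\nabla v\in L^2_{t,x}$, such that for every $\eps>0$ some approximate solution satisfies
\begin{gather}
\rho\ge\underline\rho/2,\qquad \|\rho-\varrho\|_{L^1}\le\eps,\qquad
0<\|\nabla(u-v)\|_{L^2_{t,x}}\le\eps,\label{eq:close}\\
\int a_Z(t)=M,\qquad \int e_Z(t)+\int_0^t\|\nabla u\|_{L^2}^2=E_0\qquad(t>0).\label{eq:totals}
\end{gather}
As $t\to0$, we have $\rho(t)\to\rho_0$ in $L^1$ and $\int j_Z(t)\cdot\varphi\to\int\rho_0u_0\cdot\varphi$ for smooth divergence-free $\varphi$.

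Any global Leray--Hopf solution with density at least $\underline\rho$ can serve as $(\varrho,v)$. If $v$ is smooth near $t=0$, then $u(t)\to u_0$ in $H^{d/2}$.
\end{prop}

\begin{prop}[One step]\label{prop:step}
Let $Z$ be an approximate solution, let $(a,V)\in\mathcal A$, and let $\eps>0$. There is an approximate solution $Z^+$, equal to $Z$ near $t=0$, in which $(a,V)$ is replaced by finitely many streams whose maximal sizes sum to at most $\eps$. The other streams are unchanged. Moreover $\rho^+\ge\rho$, and for every $t$,
\begin{gather}
\|u^+-u\|_{H^{d/2}}+\|\nabla(u^+-u)\|_{L^2_{t,x}}
+\|\Pi^+\nn(u^+)-\Pi\nn(u)\|_{L^1}+|b^+-b|\le\eps,\label{eq:step1}\\
\|(\rho^+\mm(u^+)-\rho\mm(u))(t)\|_{L^1}\le|\mm(V)|\,\bar a(t)+\eps.\label{eq:step2}
\end{gather}
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
If $u_0$ is constant, take $\rho=\rho_0(x-tu_0)$, $u=u_0$ and $\Pi=0$. Otherwise let $Z^0$ be given by Proposition~\ref{prop:initial}, enumerate its streams, and fix $0<\eps'<\|\nabla(u^0-v)\|_{L^2_{t,x}}$.

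\proofstep{Step 1: Removing all streams}
We keep a queue of streams, initially empty. At stage $n\ge1$, choose $\chi_n\in C_c^\infty((0,\infty);[0,1))$ such that the current reservoir satisfies $(1-\chi_n)|b|\le2^{-n}$ on $[1/n,n]$. Replace $b$ by the reservoir $(1-\chi_n)b$ and the streams $(\chi_nb_0,0)$, $(\chi_nb_1,\pm\mathbf e_1)$. This does not change $Y_Z$. Append these three streams and the $n$th stream of $Z^0$ to the queue. Then apply Proposition~\ref{prop:step}, with tolerance $2^{-n}\eps'$, to the first stream in the queue, and append the streams it creates. Call the result $Z^n$. Every stream is eventually removed.

Fix a compact interval $I\subset(0,\infty)$. The maximal sizes on $I$ of all streams that ever occur have a finite sum. Indeed, finitely many streams of $Z^0$ meet $I$, and those created at a late stage $n$ contribute $O(2^{-n})$. Hence the streams and reservoir of $Z^n$ tend to zero in $C(I;L^1)$.

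By \eqref{eq:step1} and \eqref{eq:step2}, the fields $\rho^n\mm(u^n)$ and $\Pi^n\nn(u^n)$ converge in $C(I;L^1)$. The differences $u^n-u^0$ converge uniformly in $H^{d/2}$, and $\nabla u^n$ converges in $L^2_{t,x}$. Let $\rho,u,\Pi$ be the limits of $\rho^n,u^n,\Pi^n$. At each fixed time, a subsequence converging almost everywhere identifies the limiting fluxes as $\rho\mm(u)$ and $\Pi\nn(u)$. This proves \eqref{eq:INS} for $t>0$, and (ii).

\proofstep{Step 2: Energy and initial values}
Each $Z^n$ has the same fields and total flux as $Z^0$ near $t=0$. Integrating \eqref{eq:approx} in space therefore gives \eqref{eq:totals} for $Z^n$. In the limit, $\int\rho=M$ and the energy equality holds for all $t>0$. Since $\rho\ge\rho^0$,
\begin{equation}\label{eq:massgap}
\|(\rho-\rho^0)(t)\|_{L^1}=M-\int\rho^0(t)\le\|(\varrho-\rho^0)(t)\|_{L^1}.
\end{equation}
In particular $\rho(t)\to\rho_0$ in $L^1$ as $t\to0$.

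Let $\varphi$ be smooth and divergence-free. The momentum balance and \eqref{eq:totals} give
\[
\Bigl|\int(j_{Z^n}(t)-\rho_0u_0)\cdot\varphi\Bigr|\le C_\varphi(t+\sqrt t\,)
\]
uniformly in $n$. The same bound holds for $\rho u$, and \eqref{eq:weak} follows. Expanding the square now yields
\[
\limsup_{t\to0}\int\rho|u-\varphi|^2\le\int\rho_0|u_0-\varphi|^2 .
\]
The right side can be made arbitrarily small, so $\sqrt\rho\,u\to\sqrt{\rho_0}\,u_0$ in $L^2$. For $t>0$, the field $\sqrt\rho\,u$ is continuous in measure and has continuous norm. This proves (i).

\proofstep{Step 3: Nonuniqueness}
By \eqref{eq:close}, \eqref{eq:massgap} and the choice of $\eps'$,
\[
\|\rho-\varrho\|_{L^\infty_tL^1}\le2\eps,\qquad 0<\|\nabla(u-v)\|_{L^2_{t,x}}\le2\eps .
\]
Letting $\eps\to0$ gives infinitely many solutions and the approximation statement. For smooth data, let $(\varrho,v)$ be the local classical solution \cite{Dan}, continued as a Leray--Hopf solution by \cite[Theorem~2.1]{Lions}. Then $u^0(t)\to u_0$ in $H^{d/2}$. The same holds for $u$, because $u-u^0$ is a uniform limit of fields vanishing near $t=0$.
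\end{proof}

\section{Preliminaries}\label{sec:tools}

\subsection{Periodic operators}

For a vector field $F$ put
\[
\Rs F=\nabla\Delta^{-1}F+(\nabla\Delta^{-1}F)^T-\nabla^2\Delta^{-2}\D F .
\]
This matrix is symmetric and $\D\Rs F=F-\bar F$. Let $K(x)=1+\dist(x,0)^{1-d}$. We call a kernel \emph{admissible} if it is smooth away from the origin and bounded by a multiple of $K$. By the standard bounds on the Green functions of $\Delta$ and $\Delta^2$, the operators $\Delta^{-1}$, $\nabla\Delta^{-1}$, $\Rs$ and the mean have admissible kernels.

\begin{lem}[Flux of a transported scalar]\label{lem:flux}
Let $V\in\RR^d$, $\se\in\RR$ and $D_V=\partial_t+V\cdot\nabla$. For a smooth scalar $F$, put $g=D_VF$ and
\[
Y_\se[F]=\bigl(\bar F,\ \bar FV+\nabla\Delta^{-1}g,\ \Rs(gV)-(\partial_t\Delta^{-1}g)\Id,\ \se\bar F,\ \se\nabla\Delta^{-1}g\bigr).
\]
Then $\cD Y_\se[F]=g\,(1,V,\se)$. Each entry of $Y_\se[F]$ is a sum of convolutions of $F$, $D_VF$, $D_V^2F$ with admissible kernels.
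\end{lem}

\begin{proof}
The identity follows from $\bar g=\bar F'$. For the last assertion write $\partial_t\Delta^{-1}g=\Delta^{-1}D_Vg-V\cdot\nabla\Delta^{-1}g$.
\end{proof}

\subsection{Decomposition into streams}

Let $\MM$ be the space of constant fluxes with $\Tr\Sigma=2e$. Let $\MM_+\subset\MM$ be the open set on which $\bigl(\begin{smallmatrix}a&j^T\\ j&\Sigma\end{smallmatrix}\bigr)$ is positive definite.

\begin{lem}[Geometric lemma]\label{lem:cone}
There are vectors $V_i$ and smooth functions $\Gamma_i\ge0$ on $\MM_+$, with locally finite supports, such that $Y=\sum_i\Gamma_i(Y)\mm(V_i)$ for all $Y\in\MM_+$.
\end{lem}

\begin{proof}
Consider a nonzero linear functional on $\MM$ which is nonnegative on every $\mm(V)$. As a polynomial in $V$ it has no cubic part. It is therefore given by a nonzero positive semidefinite form in $(1,V)$, and so it is positive on $\MM_+$. By separation, $\MM_+$ lies in the interior of the convex cone generated by the $\mm(V)$. Each point of $\MM_+$ is thus interior to a simplex whose vertices are finite nonnegative combinations of the $\mm(V)$. Barycentric coordinates give the decomposition locally, and a partition of unity completes the proof.
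\end{proof}

\subsection{A logarithmic cutoff}

\begin{lem}[Localized velocity fields]\label{lem:cutoff}
For each integer $N\ge1$ there is a linear map $v\mapsto W_N[v]$ on smooth divergence-free fields of $\RR^d$ with the following properties. The field $W_N[v]$ is smooth and divergence-free, equals $v$ on $B_{4^{-N}}$, and is supported in $B_{2^{-N}}$. With norms of $v$ taken on $B_1$,
\[
|W_N[v]|\le C\|v\|_{C^0},\qquad |\nabla W_N[v]|\le C\|v\|_{C^1}K_N,\qquad
\|W_N[v]\|_{H^{d/2}}\le CN^{-1/2}\|v\|_{C^d},
\]
where $K_N$ is independent of $v$, $\|K_N\|_{L^1}\le C2^{-N}$ and $\|K_N\|_{L^2}\le CN^{-1/2}$.
\end{lem}

\begin{proof}
The antisymmetric matrix
\[
A(y)=\int_0^1s^{d-2}\bigl(v(sy)\otimes y-y\otimes v(sy)\bigr)\dd s
\]
satisfies $\D A=\int_0^1\partial_s(s^{d-1}v(sy))\dd s=v$. Fix $\chi\in C_c^\infty(B_2)$ equal to one on $B_1$, and set
\[
w_j=\D(\chi(2^j\cdot)A),\qquad W_N[v]=\frac1N\sum_{j=N+1}^{2N}w_j,\qquad
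K_N=\frac1N\sum_{j=N+1}^{2N}2^j\one_{B_{2^{1-j}}}.
\]
Since $|A(y)|\le C|y|\|v\|_{C^0}$, we have $|\nabla^kw_j|\le C2^{jk}\|v\|_{C^k}$. This gives the pointwise bounds. The bounds on $K_N$ follow from $K_N\le CN^{-1}\min\{4^N,|y|^{-1}\}\one_{B_{2^{-N}}}$. Finally, for $i\le j$,
\[
|\langle w_i,w_j\rangle_{H^{d/2}}|\le\|w_i\|_{H^d}\|w_j\|_{L^2}\le C2^{-(j-i)d/2}\|v\|_{C^d}^2 .
\]
Summing over $i,j$ gives the last estimate.
\end{proof}

\section{One step of the iteration}\label{sec:step}

We prove Proposition~\ref{prop:step}. Choose open intervals $I_0\Subset\dots\Subset I_{d+2}\Subset(0,\infty)$ and cutoffs $\eta_k\in C_c^\infty(I_k;[0,1])$. We require $\eta_0=1$ on the time support of $a$, and $\eta_{k+1}=1$ on $I_k$.

The construction has two integer parameters, with $2^N>2\lambda$. Constants do not depend on them. We write $o(1)$ for quantities that vanish when first $N\to\infty$ and then $\lambda\to\infty$. Errors are measured by
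\[
[Y]=\int\sup_t|Y(t,x+Vt)|\dd x .
\]
Convolution in space satisfies $[k*Y]\le\|k\|_{L^1}[Y]$.

\subsection{Moving profiles and the velocity perturbation}

Let $x_i$ be the $\lambda^d$ points of the lattice $\lambda^{-1}\mathbb Z^d$ in $\TT^d$, and put $X_i=x_i+Vt$. Let $\Theta_0\ge0$ be smooth, periodic under this lattice, of mean one, and supported within distance $4^{-N}$ of the $x_i$. With $\Theta=\Theta_0(x-Vt)$, set
\[
\rho^+=\rho+a\Theta,\qquad u^+=u+w,\qquad
w=\eta_0(t)\sum_iW_N\bigl[V-u(t,X_i+\cdot)\bigr](x-X_i).
\]
By Lemma~\ref{lem:cutoff}, $\D w=0$, $|w|\le C$, and
\begin{equation}\label{eq:w}
\|w\|_{H^{d/2}}+[w]+[\nabla w]+[|\nabla w|^2]=o(1).
\end{equation}
Moreover $u^+=V$ on the support of $a\Theta$, so
\begin{equation}\label{eq:exact}
\rho^+\mm(u^+)=\rho\,\mm(u^+)+a\Theta\,\mm(V).
\end{equation}

\subsection{The error}

Put $F=a(\Theta-1)$ and $z=|\nabla u^+|^2-|\nabla u|^2$. Define
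\begin{align*}
Y_0={}&-\rho\bigl(\mm(u^+)-\mm(u)\bigr)-\Pi\bigl(\nn(u^+)-\nn(u)\bigr)-Y_{|V|^2/2}[F]\\
&+\bigl(0,\,0,\,\nabla w+\nabla w^T,\,0,\,\tfrac12\nabla(|u^+|^2-|u|^2)-\nabla\Delta^{-1}z\bigr).
\end{align*}
This flux is smooth and supported in $I_0$. Lemma~\ref{lem:flux} gives $\cD(F\mm(V))=\cD Y_{|V|^2/2}[F]$. Hence, by \eqref{eq:approx} and \eqref{eq:exact},
\begin{equation}\label{eq:residual}
\cD\Bigl[\rho^+\mm(u^+)+\Pi\nn(u^+)+\rr(b)+\sum_{\mathcal A\setminus\{(a,V)\}}a'\mm(V')+Y_0\Bigr]
=\cV(u^+)+(0,0,\bar z).
\end{equation}

We claim that
\begin{equation}\label{eq:Y0}
[Y_0]+\sup_t|\bar F|+\sup_t|\bar z|=o(1).
\end{equation}
The terms without $F$ are covered by \eqref{eq:w}. Since $D_V\Theta=0$, the others are of the form $k*(f(\Theta-1))$, with $k$ admissible and $f$ a fixed smooth function. Write $k=k_1+k_2$ with $k_1$ smooth and $\|k_2\|_{L^1}\le\delta$. Averaging over lattice cells gives $|k_1*(f(\Theta-1))|\le C_\delta/\lambda$, uniformly in $N$. The other part satisfies $[k_2*(f(\Theta-1))]\le2\delta\|f\|_\infty$. As $\delta$ is arbitrary, the claim follows.

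\subsection{The new streams}

For a flux $Y$ put $\pi(Y)=(\Tr\Sigma-2e)/d$, so that $Y-\pi(Y)\nn(u^+)\in\MM$. Let
\[
\se=\tfrac12|V|^2+\tfrac d2,\qquad Y_*=(1,V,V\otimes V,\se,\se V).
\]
Then $\pi(Y_*)=-1$, and $Y_*+\nn(u^+)$ lies in $\MM_+$. Since $|u^+|\le C$ on $I_{d+2}$, there is $c>0$ such that $Y-\pi(Y)\nn(u^+)$ stays in a fixed compact subset of $\MM_+$ whenever $|Y-Y_*|\le c$.

Suppose that $Y_k$ is smooth, is supported in $I_k$, and satisfies $|Y_k|\le\Psi_k(x-Vt)$ with $\Psi_k$ smooth and positive. By \eqref{eq:Y0}, this holds for $k=0$ with $\|\Psi_0\|_{L^1}=o(1)$. Set
\[
h_k=c^{-1}\eta_{k+1}(t)\Psi_k(x-Vt),\qquad
S_k=h_kY_*+Y_k=h_k\Bigl(Y_*+\frac{cY_k}{\Psi_k(x-Vt)}\Bigr).
\]
By Lemma~\ref{lem:cone}, $S_k$ is the sum of $\pi(S_k)\nn(u^+)$ and the fluxes of finitely many streams. Their velocities belong to a fixed finite set. Their densities, and $|\pi(S_k)|$, are bounded by $Ch_k$.

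The cloud $h_kY_*$ is itself not balanced, because of the time cutoff. We have $\cD(h_kY_*)=D_Vh_k\,(1,V,\se)$. Put $Y_{k+1}=-Y_\se[h_k]$. By Lemma~\ref{lem:flux}, this flux is supported in $I_{k+1}$, and
\[
\cD Y_k=\cD S_k+\cD Y_{k+1},\qquad |Y_{k+1}|\le\Psi_{k+1}(x-Vt),\qquad \Psi_{k+1}=CK*\Psi_k .
\]
We do this for $k=0,\dots,d$. Since $K\in L^{(d+1)/d}$, Young's inequality gives $\|\Psi_{d+1}\|_\infty\le C\|\Psi_0\|_{L^1}$.

For the last round, replace $\Psi_{d+1}$ by its supremum. A constant majorant travels with any velocity, so we may define $h_{d+1}$ and $S_{d+1}$ as above with $V=0$ in $Y_*$. Then $h=h_{d+1}$ depends only on time, $\sup h=o(1)$, and
\[
\cD Y_0=\sum_{k=0}^{d+1}\cD S_k-h'\,(1,0,\tfrac d2).
\]

\subsection{Proof of Proposition~\ref{prop:step}}

\begin{proof}
Replace $(a,V)$ by the streams contained in $S_0,\dots,S_{d+1}$, and put $\Pi^+=\Pi+\sum_k\pi(S_k)$. Define $b^+$ by
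\[
b_1^+=b_1-\tfrac d2h-\int_0^t\bar z,\qquad b_0^++2b_1^+=b_0+2b_1-h .
\]
Then \eqref{eq:residual} becomes \eqref{eq:approx} for $Z^+$. The difference $b^+-b$ is $o(1)$ and vanishes before $I_{d+2}$, so $b^+$ is a reservoir. The sizes of the new streams and $\|\Pi^+-\Pi\|_{L^1}$ are at most $C\|\Psi_0\|_{L^1}=o(1)$. With \eqref{eq:w}, this gives \eqref{eq:step1}. Finally $\int a\Theta=\bar a+\bar F$, so \eqref{eq:exact} gives \eqref{eq:step2}.
\end{proof}

\section{Regularization and proof of Proposition~\ref{prop:initial}}\label{sec:initial}

Let $\sI$ be the identity of $\RR^{1+d}$, and put $\sJ=\mathrm{diag}(0,\Id)$ and $\sq(V)=(1,V)\otimes(1,V)$. By the Cauchy--Schwarz inequality, for $s>0$,
\begin{equation}\label{eq:CS}
\sq(V)+s^{-1}|V-W|^2\sJ\ge(1+s)^{-1}\sq(W).
\end{equation}
Let $\sA=\bigl(\begin{smallmatrix}a&j^T\\ j&\Sigma\end{smallmatrix}\bigr)\ge0$ be a time-dependent matrix of measures, and let $u$ be divergence-free. We call $(\sA,u)$ a \emph{subsolution} if
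\[
\partial_ta+\D j=0,\qquad \partial_tj+\D\Sigma=\Delta u\quad\text{modulo gradients},
\]
with initial values $\rho_0$ and $\rho_0u_0$, the latter as in \eqref{eq:weak}. Its energy is
\[
\cE(t)=\frac12\int\Tr\Sigma(t)+\int_0^t\|\nabla u\|_{L^2}^2 .
\]
Adding $\pi(t,x)\sJ$ with $\pi\ge0$ preserves subsolutions and increases $\cE$ by $\frac d2\int\pi$. In this section constants depend only on $d$, $M$, $E_0$ and $\underline\rho$.

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
\leavevmode
\proofstep{Step 1: Truncated densities}
By \cite[Theorem~2.1]{Lions}, the data $(\min\{\rho_0,n\},u_0)$ have a global Leray--Hopf solution $(\varrho_n,v_n)$. Its density is renormalized and has a distribution function independent of time. Along a subsequence, $v_n\rightharpoonup v$ in $L^2_{\rm loc}H^1$.

For $n\ge k$, the function $\min\{\varrho_n,k\}$ solves the transport equation with velocity $v_n$ and a fixed bounded datum. Such solutions converge in $C([0,T];L^1)$ when the velocities converge weakly in $L^2_tH^1$; see \cite{DPL} and \cite[Theorem~2.4]{Lions}. The remainder $(\varrho_n-k)_+$ has mass at most $\int(\rho_0-k)_+$. Hence $\varrho_n\to\varrho\ge\underline\rho$ in $C([0,T];L^1)$ for every $T$.

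It follows that $\sqrt{\varrho_n}\,v_n\rightharpoonup\sqrt\varrho\,v$ and $\varrho_nv_n\rightharpoonup\varrho v$. Let $\sA_0$ be a weak limit of $\varrho_n\sq(v_n)$. Then $(\sA_0,v)$ is a subsolution with first row $(\varrho,\varrho v)$, and
\[
\sA_0\ge\varrho\,\sq(v),\qquad \cE\le E_0\quad\text{almost everywhere}.
\]
Only these facts and the stated properties of $\varrho$ are used below. They also hold for any Leray--Hopf solution with density at least $\underline\rho$, if we take $\sA_0=\varrho\,\sq(v)$.

Put $G(t)=\int_0^t\|\nabla v\|^2_{L^2}\le E_0$. We claim that $G(t)>0$ for $t>0$. Otherwise, by conservation of momentum, $v$ equals a constant vector $c$ for small times. The initial condition then makes $u_0-c$ orthogonal to $\mathcal H$, so $u_0=c$. This case is excluded.

\proofstep{Step 2: Releasing mass}
For a small $\kappa>0$, put
\[
\alpha=\kappa G,\qquad\theta=1-\alpha^2,\qquad r=\kappa^2G^3,\qquad u_1=\theta v .
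\]
For $t\ge s$, let $\mathsf F_s(t)$ be the image of the measure $\varrho\,\sq(v)(s)\dd x$ under $x\mapsto x+(t-s)v(s,x)$. It solves the two balance laws with zero right side. Set
\[
\sA_1(t)=\theta(t)\sA_0(t)-\int_0^t\theta'(s)\mathsf F_s(t)\dd s .
\]
The two terms produce opposite sources $\pm\theta'(\varrho,\varrho v)$. Hence $(\sA_1,u_1)$ is a subsolution, and its energy is at most
\[
\theta(E_0-G)-\int_0^t\theta'(E_0-G)+\int_0^t\theta^2G'
=E_0-\int_0^t\theta\alpha^2G'\le E_0-\frac r4 .
\]

Choose a smooth, positive, nondecreasing $\nu\le\kappa r$ on $(0,\infty)$. Two applications of \eqref{eq:CS} give
\[
\theta\varrho\,\sq(v)+\alpha^3\varrho|v|^2\sJ\ge(1-\alpha)\varrho\,\sq(u_1),\qquad
2\nu\,\sq(u_1)+\nu(2|u_1|^2+1)\sJ\ge\nu\sI .
\]
Let $\sA_2$ be $\sA_1$ plus these two multiples of $\sJ$. They cost at most $C\kappa r$ in energy. For small $\kappa$ we obtain
\begin{equation}\label{eq:A2}
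\sA_2\ge\sigma\,\sq(u_1)+\nu\sI,\qquad
\sigma=(1-\alpha)\varrho-2\nu\ge\tfrac34\underline\rho,\qquad \cE\le E_0-\frac r5 .
\end{equation}

\proofstep{Step 3: Smoothing}
Let $(\phi_n)_{n\in\mathbb Z}$ be a smooth dyadic partition of unity on $(0,\infty)$. We use a spatial scale $\ell=\sum c_n\phi_n$, with $c_n>0$, and time mollifiers $\omega_n$ of width $\tau_n$. Each error below tends to zero on a given dyadic interval as finitely many $c_n$, and then finitely many $\tau_n$, tend to zero. It can therefore be made smaller than any prescribed positive continuous function of $t$. In particular we take $\ell+|\ell'|\le\nu$.

Let $\xi$ be a standard Gaussian vector, and let $\mathsf B$ be the matrix with $\mathsf B(1,V)=(1,V+\ell'\xi)$. Put
\[
\sA_3=\EE\bigl[\mathsf B\,\sA_2(t,x-\ell\xi)\,\mathsf B^T\bigr],\qquad u_3=\EE\,u_1(t,x-\ell\xi).
\]
For each $\xi$ this is a change of frame, which creates the force $\ell''\xi\,a_2(t,x-\ell\xi)$. Its expectation is the gradient $-\ell\ell''\nabla a_3$. So $(\sA_3,u_3)$ is a subsolution, smooth in space. Its kinetic energy exceeds that of $\sA_2$ by $\frac d2M\ell'^2$.

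Next put $\sA_4=\sum\phi_n\,\omega_n*\sA_3$ and $u=\sum\phi_n\,\omega_n*u_3$. With $\mathbb P$ the Leray projection, the errors in the two equations are
\[
g_1=\sum\phi_n'(\omega_n*a_3-a_3),\qquad g_2=\sum\phi_n'(\omega_n*\mathbb Pj_3-\mathbb Pj_3).
\]
They are smooth and have mean zero. They are uniformly small, because the equations make $a_3$ and $\mathbb Pj_3$ continuous. Subtract $\nabla\Delta^{-1}g_1$ from the entry $j$ of $\sA_4$, and $\Rs g_2$ from the entry $\Sigma$. This gives a smooth subsolution $(\sA,u)$.

Write $U=u_1+\ell'\xi$, and denote the combined average by
\[
\langle F\rangle(t,x)=\sum_n\phi_n(t)\int\omega_n(t-s)\,\EE\,F(s,x-\ell(s)\xi,\xi)\dd s .
\]
Thus $u=\langle U\rangle$. Since $\EE[\mathsf B\mathsf B^T]\ge\sI$, we deduce from \eqref{eq:A2} that, for small scales and all $t>0$,
\begin{equation}\label{eq:A}
\sA\ge\langle\sigma\,\sq(U)\rangle+\frac\nu2\sI,\qquad
\|\nabla(u-u_1)\|_{L^2((0,t)\times\TT^d)}\le\nu(t),\qquad \cE\le E_0-\frac r6 .
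\end{equation}

\proofstep{Step 4: The fluid density}
Write $\sigma=\underline\rho/2+\sigma_1$, so that $\sigma_1\ge\underline\rho/4$. Put $\sigma_2=\langle\sigma_1\rangle$ and $\tilde u=\langle\sigma_1U\rangle/\sigma_2$. Jensen's inequality gives
\[
\langle\sigma\,\sq(U)\rangle\ge\tfrac12\underline\rho\,\sq(u)+\sigma_2\,\sq(\tilde u).
\]
With $\sigma_2=\sigma_2(t,x)$ held fixed inside the averages, we have $\tilde u-u=\langle(\sigma_1/\sigma_2-1)U\rangle$. Therefore
\[
\|\tilde u-u\|_{L^1}^2\le\int\langle|\sigma_1/\sigma_2-1|\rangle\dd x\ \int\langle(\sigma_1/\sigma_2+1)|U|^2\rangle\dd x .
\]
The second factor is bounded. The first tends to zero with the scales, locally uniformly in time, because $\sigma_1\in C_tL^1$.

Set
\[
s=\nu+\frac{|\tilde u-u|^2}\nu,\qquad \rho=\frac{\underline\rho}2+\frac{\sigma_2}{1+s},
\]
and add $\nu\sigma_2\sJ$ to $\sA$. By \eqref{eq:CS} and \eqref{eq:A}, we now have
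\begin{equation}\label{eq:final}
\sA-\rho\,\sq(u)\ge\tfrac\nu2\sI,\qquad \cE\le E_0 .
\end{equation}
The functions $\sigma_2(t)$ are uniformly integrable on bounded time intervals, and $s\to\nu$ in measure. For small scales, then, $\|\rho-\sigma\|_{L^1}\le C\nu$. Hence $\|(\rho-\varrho)(t)\|_{L^1}\le C\kappa G(t)$. Also
\[
\|\nabla(u_1-v)\|_{L^2_{t,x}}=\kappa^2\bigl(G(\infty)^5/5\bigr)^{1/2},\qquad
\|\nabla(u-u_1)\|_{L^2_{t,x}}\le\kappa^3G(\infty)^3 .
\]
This proves \eqref{eq:close} for small $\kappa$. The assertions about $t\to0$ hold because $\alpha$, $\nu$, $\ell$, $\ell'$ and the time scales vanish in that limit.

\proofstep{Step 5: The streams}
Add $\frac2d(E_0-\cE(t))\sJ$ to $\sA$, so that $\cE=E_0$. Let $\Pi$ be the smooth pressure of this subsolution, and take $b_0=b_1=\nu/10$. By \eqref{eq:final}, the matrix
\[
\sA-\rho\,\sq(u)-b_0\sq(0)-b_1\sq(\mathbf e_1)-b_1\sq(-\mathbf e_1)
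\]
is positive definite. It determines the entries $a,j,\Sigma$ and $e=\frac12\Tr\Sigma$ of a smooth field $Y$ with values in $\MM_+$. The entry $q$ is still free.

With $Y$ in place of the sum over streams, the first two equations of \eqref{eq:approx} hold. The third prescribes $\D q$ as a smooth function of mean $-\cE'=0$, and we solve it with $\nabla\Delta^{-1}$. The streams $(\phi_n\Gamma_i(Y),V_i)$ from Lemma~\ref{lem:cone} form a locally finite family. They complete the approximate solution, and \eqref{eq:totals} holds.
\end{proof}

\section{The planar construction}\label{sec:plane}

The previous iteration gives no control beyond $L^1$. We now use one in which the continuity equation holds exactly and each particle has a very small fixed mass. Let $d=2$ and put
\[
\gamma=\frac{1-\beta}2,\qquad \Ent\rho=\int\rho\log^\beta(e+\rho),\qquad
\cM(\rho,u)=\partial_t(\rho u)+\D(\rho u\otimes u).
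\]
Write $D_tw=\partial_tw+w\cdot\nabla w$. A pair consisting of a density and a velocity is \emph{regular} if, outside a closed space--time set whose time slices are all null, the density is locally constant and the velocity is smooth.

Let $\|\cdot\|_*$ be the norm dual to $C^{1/2}(\TT^2)$. The adjoint of $\Rs$ maps $L^\infty$ to $C^{1/2}$, so
\begin{equation}\label{eq:star}
\|\Rs F\|_{L^1}+|\bar F|\le C\|F\|_* .
\end{equation}

\subsection{Gathering mass}

\begin{lem}[Gathering]\label{lem:gather}
Let $Q=[-\frac12,\frac12]^2$. For every large integer $N$ there is a regular pair $(\mu,w)$ on $[0,1]\times\RR^2$, supported in $Q$, such that $0\le\mu\in C_tL^1$ and
\[
\partial_t\mu+\D(\mu w)=0,\qquad \mu(0)=\one_Q,\qquad \mu(1)=16^N\one_{4^{-N}Q},\qquad \Ent\mu\le CN^\beta .
\]
Here $w=\sum_{q\ge1}w_q$. The $w_q$ are smooth, divergence-free and compactly supported in $(0,1)\times\operatorname{int}Q$. They have disjoint time supports and satisfy
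\begin{equation}\label{eq:gather}
\|w_q\|_\infty+N^{1/2}\|\nabla w_q\|_{L^2}+2^N\|\nabla w_q\|_{L^1}+\|(1+\mu)D_tw_q\|_{L^1}\le C2^{-q/2}.
\end{equation}
The constants depend only on $\beta$.
\end{lem}

\begin{proof}
Fix an odd integer $k$ with $18^\beta k^{\beta-1}<1$. Put $P=19k^2$, $N_q=(18k)^qN$ and $r_q=4^{-N_q}$.

\proofstep{Step 1: The recursion}
A \emph{task} of generation $q$ lasts for a time $(3k)^{-q}$. It moves the mass $P^{-2q}$, uniformly distributed on a square $A$, to the uniform distribution on the concentric square $B$ of side $r_q$. Time reversals are also called tasks. The lemma asks for the task of generation zero with $A=Q$. For $q\ge1$, the side $L$ of $A$ will lie in $[r_{q-1}/P,P^{-q}]$. In all cases $r_q\le L/(100k)$ when $N$ is large.

Divide each of $A$ and $B$ into $P^2$ square cells, grouped into $k$ equal vertical strips. Number the strips from the centre outwards, so that the first $j$ form a rectangle. Divide the time interval into $k$ equal parts. The $j$th part has three equal phases.
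\begin{enumerate}[label=(\arabic*)]
\item Tasks of generation $q+1$ run simultaneously in the cells of the $j$th strip of $A$. They leave a block of side $r_{q+1}$ at the centre of each cell.
\item The blocks are translated to the centres of the cells of the $j$th strip of $B$.
\item Reversed tasks of generation $q+1$ spread the blocks over those cells.
\end{enumerate}

\proofstep{Step 2: The translations}
Finitely many distinct points of a connected open planar set can be moved to any other distinct positions along smooth paths without collisions. Apply this inside the first $j$ strips of $A$, with the central square of side $L/(4k)$ removed if $j\ge2$. Bring the blocks to fixed positions on the boundary of the central square of side $L/(2k)$. Contract this configuration homothetically onto the boundary of $2B$, the concentric double of $B$. Then apply the same fact inside $3B$, with the filled strips removed.

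The first and last motions are rescaled copies of finitely many fixed ones. We thus obtain paths $X_i$, constant near the ends of the phase, with
\[
|\dot X_i|\le C(3k/P)^q,\qquad|\ddot X_i|\le C(9k^2/P)^q\le C2^{-q}.
\]
They stay at distance at least $cr_q$ from each other, from the resting mass and from $\partial A$.

During this phase we use the velocity $\sum_iW_{N_{q+1}}[\dot X_i](x-X_i)$. Since $2^{-N_{q+1}}\ll r_q$, it translates the blocks rigidly and touches no other mass. Let $w_{q+1}$ be the sum of these velocities over all tasks of generation $q$. Time reversal maps middle phases to middle phases. Hence $w_{q+1}$ is supported at times whose first base-$3k$ digit congruent to $1$ modulo $3$ is in place $q+1$. These sets of times are disjoint.

At most $n=(P^2/k)^{q+1}$ blocks move at once. Lemma~\ref{lem:cutoff} gives
\[
\|\nabla w_{q+1}\|_{L^2}^2\le\frac{Cn(3k/P)^{2q}}{N_{q+1}}\le\frac{C2^{-q}}N,\qquad
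\|\nabla w_{q+1}\|_{L^1}\le Cn2^{-N_{q+1}}\le C2^{-q-N}.
\]
On a block, $D_tw_{q+1}=\ddot X_i$. On the rest of its support, $\mu=0$ and $|D_tw_{q+1}|\le C|\ddot X_i|+CK_{N_{q+1}}(x-X_i)$. This proves \eqref{eq:gather}.

\proofstep{Step 3: The limit}
Let $\mu_q$ be the density obtained when each task of generation $q$ is replaced by a jump at its middle time. The tasks of generation $q$ in progress at one time have total mass and total area at most $k^{-q}$. Later generations change $\mu_q$ only within them. So $\mu_q$ converges uniformly in $L^1$ to a limit $\mu$. The jumps of $\mu_q$ have norm at most $2k^{-q}$, so $\mu$ is continuous.

Apart from the jumps, $\mu_q$ solves the continuity equation with velocity $w_1+\dots+w_q$. There are $(2P^2)^q$ tasks of generation $q$, each moving a mass $P^{-2q}$ by at most $2P^{-q}$. Their effect on a Lipschitz test function is $O((2/P)^q)$. Hence $\mu$ solves the equation with velocity $w$.

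Outside the closed space--time boxes of these tasks, $w$ is smooth and $\mu=\mu_q$ is locally constant off the boundaries of finitely many moving squares. As $q$ is arbitrary, the pair is regular. Finally, $\mu$ takes the values $0$, $1$ and $P^{-2q}r_q^{-2}$, $q\ge0$. The $q$th of the latter values carries mass at most $k^{-q}$. Therefore $\Ent\mu\le C\sum_qk^{-q}N_q^\beta\le CN^\beta$.
\end{proof}

\subsection{Inserting a particle}

Fix a point $z$, a small length $L$, a unit vector $\xi$, and numbers $\kappa,\tau\in(0,1)$. Put
\[
A=z+LQ,\qquad m=\kappa L^2,\qquad N=\lceil L^{-2-\gamma}\rceil .
\]
Let $\zeta(t)$ be smooth, with $|\zeta|\le1/10$ and $\zeta=0$ for $t\le t_1+\tau$. We define a pair $(\theta,w)$ as follows.

It vanishes before $t_1$. On $[t_1,t_1+\tau]\times A$ we rescale the pair of Lemma~\ref{lem:gather}, keeping the values of $\mu$ and multiplying the velocity by $L/\tau$. We set $\theta=\kappa(\mu-\one_A)$. Afterwards, $\theta$ is transported by
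\[
w=\dot\zeta\,W_N[\xi]\Bigl(\frac{x-z-\zeta\xi}L\Bigr).
\]
The flow of this field depends only on the value of $\zeta$. If $\zeta$ returns to zero and stays there, we may reverse the gathering, after which $(\theta,w)=0$ again. Throughout, $\partial_t\theta+\D(\theta w)=0$, $\theta\ge-\kappa$, $\int\theta=0$ and $\|\theta\|_{L^1}\le2m$.

Suppose that $\rho$ is a constant $c>\kappa$ and $u$ is smooth and divergence-free in a region, and let $\Phi(t,\cdot)$ be the flow of $u$. Assume that $\Phi$ maps a neighbourhood of the support of $(\theta,w)$ into that region. Define
\[
\rho^+=\rho+\theta\circ\Phi^{-1},\qquad u^+=u+(\nabla\Phi\,w)\circ\Phi^{-1},\qquad
X=\Phi(t,z+\zeta\xi),\qquad H=\Phi(t,z).
\]
Thus $X$ is the path of the particle and $H$ is the path of the hole it leaves. Incompressibility, the continuity equation and regularity are preserved.

\begin{lem}[One particle]\label{lem:particle}
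Assume $\tau^{-1}+|\dot\zeta|+|\ddot\zeta|^{1/2}\le\Omega\le L^{-2}$. Then $F=\cM(\rho^+,u^+)-\cM(\rho,u)$ belongs to $C_tL^1$, and
\begin{gather*}
\|F-m(\ddot X\delta_X-\ddot H\delta_H)\|_*+\|\nabla(u^+-u)\|_{L^1}\le C\tau^{-2}L^{5/2},\\
\Bigl|\int(\rho^+|u^+|^2-\rho|u|^2)-m(|\dot X|^2-|\dot H|^2)\Bigr|\le C\tau^{-2}L^{5/2},\\
\|u^+-u\|_{H^1}^2\le C\Omega^2L^{2+\gamma},\qquad \Ent\rho^+\le\Ent\rho+CL^\gamma .
\end{gather*}
The constant depends only on $\beta$, $c$ and the $C^3_{t,x}$ norm of $\Phi$.
\end{lem}

\begin{proof}
The function $c+\theta$ solves the continuity equation with velocity $w$, and $u^+\circ\Phi=\dot\Phi+\nabla\Phi\,w$. Since $w$ is a sum of smooth fields with disjoint time supports, the product rule applies term by term. It gives
\[
F\circ\Phi=\theta\ddot\Phi+(c+\theta)\bigl(\nabla\Phi\,D_tw+2\nabla\dot\Phi\,w+\nabla^2\Phi(w,w)\bigr).
\]
The series converges in $C_tL^1$ by \eqref{eq:gather}.

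During a gathering, $X=H$. The function $\theta$ has mean zero and is supported in $A$, so the first term contributes at most $CmL^{1/2}$ to $\|F\|_*$. By \eqref{eq:gather}, $|w|\le CL/\tau$ and the second term is $O(L^3\tau^{-2})$ in $L^1$. The same facts bound the change of kinetic energy.

During the translation, $\theta$ is a block of mass $m$ and side $4^{-N}L$, minus $\kappa$ times the indicator of the hole. The hole differs from $A$ only in the strip swept by $\Supp w$, which has area $O(2^{-N})$. It therefore contributes $-m\ddot H\delta_H+O(L^{5/2})$ through the term $\theta\ddot\Phi$. On the block $w=\dot\zeta\xi$, so the block contributes $m\ddot X\delta_X+O(\Omega^22^{-N})$ in total. All remaining terms are a bounded density times an expression of size $O(\Omega^22^{-N})$ in $L^1$, by Lemma~\ref{lem:cutoff}. Note that $\Omega^22^{-N}\le CL^3$. The kinetic energy splits in the same way.

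The gradient bounds follow from \eqref{eq:gather}, Lemma~\ref{lem:cutoff} and Poincar\'e's inequality. The entropy increases by at most $CL^2N^\beta\le CL^\gamma$, since $(2+\gamma)\beta\le2-\gamma$.
\end{proof}

\subsection{The approximate system}

By Galilean invariance we may assume $\int u_0=0$. By first following Leray's solution for a short time, we may also assume that $u_0$ is smooth and nonzero.

A \emph{state} on $[0,T]$ is a quadruple $(\rho,u,S,g)$ with the following properties. The pair $(\rho,u)\in C_tL^1\times C_tH^1$ is regular and starts from $(1,u_0)$, with $\inf\rho>1/2$ and $\sqrt\rho\,u\in C_tL^2$. The stress $S\in C_tL^1$ is positive semidefinite, and $g\in C([0,T];\RR^2)$. They satisfy
\begin{equation}\label{eq:state}
\partial_t\rho+\D(\rho u)=0,\qquad\D u=0,\qquad
\cM(\rho,u)+\D S-\Delta u=\rho g\quad\text{modulo gradients}.
\end{equation}
Finally, we require the gap
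\[
e(t)=E_0-\frac12\int(\rho|u|^2+\Tr S)+\frac12\Bigl|\int_0^tg\Bigr|^2-\int_0^t\|\nabla u\|_{L^2}^2
\]
to be positive for $t>0$. We write $s(t)=\int\Tr S(t)$. The uniform acceleration $g$ will be removed at the end.

Errors are absorbed as follows. Suppose the last equation in \eqref{eq:state} has an extra term $F+\D R$ on the right, with $F,R\in C_tL^1$ and $R$ symmetric. Put $R'=R+\Rs(F-\rho\bar F)$. Add $\bar F$ to $g$, and add $|R'|\Id-R'\ge0$ to $S$. Since $\int\rho=1$, this restores \eqref{eq:state}. By \eqref{eq:star}, the changes in $g(t)$ and $s(t)$ are at most
\begin{equation}\label{eq:absorb}
C\bigl(\|F(t)\|_*+\|R(t)\|_{L^1}\bigr).
\end{equation}

\subsection{Opening the gap}

A dense particle which drifts against the local acceleration of the fluid releases energy. We use a sequence of such particles, the earlier ones paying for the creation of the later ones.

\begin{prop}[Initial state]\label{prop:start}
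For every $\eps>0$ there is a state with $\sup_t\Ent\rho<\infty$ and $0<\|\rho(T)-1\|_{L^1}\le\eps$.
\end{prop}

\begin{proof}
Let $v$ be the smooth solution of the homogeneous equations with datum $u_0$. Since $\int D_tv\cdot v=-\|\nabla v\|_{L^2}^2<0$ at $t=0$, there are a point $x_0$ and a unit vector $\xi$ with $D_tv(0,x_0)\cdot\xi<0$. Fix a smooth nondecreasing $\zeta_*$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[4,\infty)$. For $j\ge n_0$, with $n_0$ large, take
\[
\tau_j=2^{-j},\qquad L_j=2^{-j^{3/2}},\qquad\kappa=\tfrac14,\qquad
z_j=x_0+\tau_j\xi^\perp,\qquad\zeta_j(t)=\tau_j^3\zeta_*(t/\tau_j).
\]
Particle $j$ has mass $m_j=L_j^2/4$ and is gathered during $[\tau_j,2\tau_j]$. The perturbations lie in disjoint strips parallel to $\xi$.

Let $X_j^0,H_j^0$ be the paths defined with the flow of $v$. Let $\omega_j$ be a spatial mollifier of width $\tau_j^{10}$, and put
\[
f=-\sum_jm_j\bigl(\ddot X_j^0\delta_{X_j^0}-\ddot H_j^0\delta_{H_j^0}\bigr)*\omega_j .
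\]
The $j$th term vanishes for $t\le2\tau_j$, and $m_j$ decays faster than every power of $\tau_j$. So $f$ is smooth. Let $U$ be the smooth solution of the homogeneous equations with force $f$ and datum $u_0$. Insert all the particles into $(1,U)$, and call the result $(\rho,u)$. The series converge by Lemma~\ref{lem:particle} with $\Omega=C/\tau_j$, and the entropy is bounded. The perturbations accumulate only on one trajectory, so the pair is regular.

Given $t>0$, let $n\ge n_0$ be the least index with $\tau_n\le t$, and put $\delta=m_n\tau_n^5$. Only particles with $j\ge n$ exist up to time $t$. By stability of smooth planar solutions, $U-v=O(m_n^{1/2})$ in $C^3_{t,x}$ up to that time. Hence the paths $X_j,H_j$ defined with $U$ differ from $X_j^0,H_j^0$ by $O(m_n^{1/2})$ in $C^2$. Mollification changes the $j$th term of $f$ by $O(m_j\tau_j^5)$ in $\|\cdot\|_*$. Lemma~\ref{lem:particle} therefore gives
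\[
\Bigl\|f+\sum_jF_j\Bigr\|_*+\|\nabla(u-U)\|_{L^1}+\|\nabla(u-U)\|_{L^2}^2\le C\delta\qquad\text{on }[0,t].
\]
Starting from $S=0$ and $g=0$, we absorb these errors. We obtain \eqref{eq:state} with $s(t)\le C\delta$.

It remains to check the gap. We have
\begin{align*}
\frac12\|U(t)\|_{L^2}^2+\int_0^t\|\nabla U\|^2_{L^2}
&=E_0-\sum_jm_j\int_0^t\bigl(\ddot X_j\cdot U(X_j)-\ddot H_j\cdot\dot H_j\bigr)+O(\delta),\\
\frac12\int\rho|u|^2(t)-\frac12\|U(t)\|^2_{L^2}
&=\sum_jm_j\int_0^t\bigl(\ddot X_j\cdot\dot X_j-\ddot H_j\cdot\dot H_j\bigr)+O(\delta).
\end{align*}
Since $\dot X_j-U(X_j)=\dot\zeta_j\,\partial_\xi\Phi$, adding the two lines gives
\[
e(t)\ge-\sum_jm_j\int_0^t\dot\zeta_j\,\ddot X_j\cdot\partial_\xi\Phi-C\delta .
\]
On the support of $\dot\zeta_j$ we have $\ddot\zeta_j=O(\tau_j)$, and $\ddot X_j\cdot\partial_\xi\Phi$ tends to $D_tv(0,x_0)\cdot\xi<0$ as $n_0\to\infty$. So the $j$th term is at least $c\,m_j\zeta_j(t)\ge0$. Particle $n+2$ has finished its drift by time $\tau_n$, and $m_{n+2}\ge2^{-7\sqrt n}m_n$. Hence
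\[
e(t)\ge m_n\tau_n^3\bigl(c\,2^{-7\sqrt n}-C\tau_n^2\bigr)>0
\]
when $n_0$ is large. Finally, $0<\|\rho(T)-1\|_{L^1}\le2\sum_jm_j\le\eps$.
\end{proof}

\subsection{Reducing the stress}

\begin{prop}[One planar step]\label{prop:reduce}
Given a state and $t_0,\eps>0$, there is a state, equal to it on $[0,t_0/2]$, such that
\begin{gather*}
\|\rho^+-\rho\|_{L^1}+\|u^+-u\|_{H^1}+|g^+-g|+|e^+-e|\le\eps,\qquad \Ent\rho^+\le\Ent\rho+\eps,\\
\|(\rho^+|u^+|^2-\rho|u|^2)(t)\|_{L^1}\le s(t)+\eps,\qquad
s^+\le\tfrac{15}{16}s+\eps\ \text{ on }[t_0,T].
\end{gather*}
\end{prop}

\begin{proof}
We choose an approximation $\tilde S$ and then parameters $h,\ell,n,L$, in this order. ``Small'' means arbitrarily small under these choices, uniformly in time.

\proofstep{Step 1: Disjoint cylinders}
The singular set is compact and has null slices. So the slices of its $\delta$-neighbourhood have uniformly small measure as $\delta\to0$. Since $S\in C_tL^1$, we can approximate it in that norm by a continuous $\tilde S\ge0$ supported away from the singular set.

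Divide $\TT^2$ into squares $D$ of side $h$, with $1/h$ even, coloured as a chessboard. Over black squares use the time intervals $J=[ih^2,(i+1)h^2]$. Over white squares use these intervals shifted by $h^2/2$. Keep the cylinders $J\times D$ which meet $\Supp\tilde S\cap\{t\ge t_0\}$. Everything below is restricted to $t\le T$.

For small $h$, these cylinders lie in $\{t>t_0/2\}$ and in a fixed compact set disjoint from the singular set. On each of them $\rho$ is constant. The flow $\Phi$, started at the beginning of $J$, is $O(h^2)$-close to the identity in $C^1$ on the concentric square $\frac9{10}D$.

For each cylinder, let $D'=\frac12D$. Let $0\le\phi\le1$ be smooth, supported in the middle three quarters of $J$, and equal to one on its middle half. Let $S_c$ be a value of $\tilde S$ in the cylinder, $\Lambda$ its largest eigenvalue, and $\xi$ a corresponding unit eigenvector. Put
\[
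S'=\sum\Lambda\phi^2\one_{D'}\,\xi\otimes\xi .
\]
Every time lies in the middle half of an interval of one of the two colours. Also $\Lambda\ge\frac12\Tr S_c$ and $|D'|=|D|/4$. Up to small errors, therefore,
\begin{equation}\label{eq:fraction}
\int\Tr S'\le s\quad\text{on }[0,T],\qquad \int\Tr S'\ge\frac s{16}\quad\text{on }[t_0,T].
\end{equation}
Moreover $S-S'$ differs by a small error in $L^1$ from the positive semidefinite field
\[
S_1=\Bigl(1-\sum\phi^2\one_{D'}\Bigr)S+\sum\phi^2\one_{D'}(S_c-\Lambda\,\xi\otimes\xi).
\]

\proofstep{Step 2: Oscillating particles}
Fix a cylinder. Choose points $z_1,\dots,z_n\in D'$ on distinct lines parallel to $\xi$, and phases $\vartheta_i$. We require the pairs $(z_i,\vartheta_i)$ to equidistribute in $D'\times\RR/2\pi\mathbb Z$ as $n\to\infty$. Fix a small $\kappa<\inf\rho-\frac12$.

Gather a particle at each $z_i$ during the first sixteenth of $J$, and dissolve it during the last sixteenth. In between, let
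\[
\zeta_i=\ell\,\eta(t)\sin\psi_i,\qquad \psi_i=\vartheta_i+\omega\int_0^t\phi,\qquad
m\omega^2\ell^2=\frac{2\Lambda|D'|}n .
\]
Here $\eta$ is a cutoff, equal to one on $\Supp\phi$, which vanishes on those two sixteenths. For small $\ell$ and $L$, the perturbations are disjoint and stay inside the cylinder. Lemma~\ref{lem:particle} applies with $\Omega=O(1/L)$, and all its right sides except $\Ent\rho$ vanish as $L\to0$.

Let $\Xi_z(\psi)=\Phi(t,z+\ell\xi\sin\psi)$, and let primes denote $\psi$-derivatives. Since $m\omega\to0$, the total force $\sum F_i$ and the change of $\int\rho|u|^2$ equal, up to small errors,
\[
m\omega^2\phi^2\sum_i\Xi_{z_i}''(\psi_i)\,\delta_{\Xi_{z_i}(\psi_i)}
\qquad\text{and}\qquad m\omega^2\phi^2\sum_i|\Xi_{z_i}'(\psi_i)|^2 .
\]
As $n\to\infty$, these sums converge to the corresponding integrals over $(z,\psi)$. By equicontinuity, the convergence is uniform in $t$, in the common shift $\omega\int_0^t\phi$, and in test functions from the unit ball of $C^{1/2}$. Thus $n$ can be fixed before $L$. After an integration by parts in $\psi$, the limits are $\D S''$ and $\int\Tr S''$, where
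\[
S''=\frac{\Lambda\phi^2}{\pi\ell^2}\int_{D'}\int_0^{2\pi}\Xi_z'\otimes\Xi_z'\,\delta_{\Xi_z}\dd\psi\dd z .
\]
As $\ell\to0$, the field $S''$ tends in $C_tL^1$ to $\Lambda\phi^2(\one_{D'}\,\partial_\xi\Phi\otimes\partial_\xi\Phi)\circ\Phi^{-1}$. This differs from $\Lambda\phi^2\one_{D'}\,\xi\otimes\xi$ by $O(h|D|)$ in $L^1$.

\proofstep{Step 3: The new state}
Sum over all cylinders. Then $\cM(\rho^+,u^+)-\cM(\rho,u)$ equals $\D S'$, up to errors for which \eqref{eq:absorb} is small. The terms $\Delta(u^+-u)$ and $(\rho^+-\rho)g$ are errors of the same kind. We replace $S$ by $S_1$ and absorb all errors.

Up to small terms, $\int\rho|u|^2$ has increased by $\int\Tr S'$ and $s$ has decreased by the same amount. So $e^+-e$ is small. It vanishes on $[0,t_0/2]$, and $e$ has a positive minimum on $[t_0/2,T]$. Hence we have a state, and \eqref{eq:fraction} gives the bound on $s^+$.

Finally, the perturbation is supported in a set of small measure on which $\rho|u|^2$ is bounded. The negative part of $\rho^+|u^+|^2-\rho|u|^2$ is therefore small in $L^1$. With \eqref{eq:fraction}, this gives the remaining estimate.
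\end{proof}

\subsection{Proof of Theorem~\ref{thm:plane}(b)}

\begin{proof}
Start from the state of Proposition~\ref{prop:start}, and let $0<\eps'<\|\rho(T)-1\|_{L^1}$. At stage $n\ge1$, first add $\frac12e(t)\Id$ to $S$. This replaces $(s,e)$ by $(s+e,e/2)$. Then apply Proposition~\ref{prop:reduce} with $t_0=T/n$ and tolerance $2^{-n}\eps'$. The quantity $d_n=s_n+2e_n$ satisfies
\[
d_n\le\tfrac{31}{32}d_{n-1}+3\cdot2^{-n}\eps'\qquad\text{on }[T/n,T].
\]
Hence $\sum_nd_n(t)<\infty$ for each $t>0$.

It follows that $(\rho_n,u_n,g_n)$ converges in $C_tL^1\times C_tH^1\times C_t$. For each $t>0$, the stress and the gap tend to zero and $\rho_n|u_n|^2$ converges in $L^1$. Together with convergence in measure, this gives $\sqrt{\rho_n}\,u_n\to\sqrt\rho\,u$ in $L^2$. The kinetic energies and stresses are uniformly bounded, because $e_n\ge0$. By dominated convergence, the limit solves \eqref{eq:state} with $S=0$, $e=0$ and the given data. The field $\sqrt\rho\,u$ is continuous in measure and has continuous norm, so it lies in $C_tL^2$. We have $\rho\ge1/2$, and Fatou's lemma bounds $\Ent\rho$.

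The total momentum is $p(t)=\int_0^tg$. With $y(t)=\int_0^tp$, the pair
\[
\rho(t,x+y(t)),\qquad u(t,x+y(t))-p(t)
\]
solves the unforced equations. Its kinetic energy is $\frac12\int\rho|u|^2-\frac12|p|^2$, so $e=0$ is its energy equality. Finally, $0<\|\rho(T)-1\|_{L^1}\le2\eps$. Since $\eps$ is arbitrary, there are infinitely many solutions.
\end{proof}

\section{Uniqueness at finite entropy}\label{sec:unique}

\begin{proof}[Proof of Theorem~\ref{thm:plane}(a)]
Extend $u$ periodically, and let $h$ be the spatial maximal function of $|\nabla u|$. For $0<\delta<1/2$ put
\[
g_\delta(x)^2=\int_{B(x,2)}\frac{|\nabla u(z)|^2}{(\delta+|z-x|)^2}\dd z,
\qquad\text{so that}\qquad \|g_\delta\|_{L^2_{t,x}}^2\le C\log(1/\delta)\|\nabla u\|_{L^2_{t,x}}^2 .
\]

\proofstep{Step 1: A pointwise estimate}
Let $x,y$ be Lebesgue points of $u(t)$, lifted so that $|x-y|$ is their distance on the torus. With $R=\delta+|x-y|$,
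\[
|u(x)-u(y)|\le C\int_{B(x,R)}|\nabla u(z)|\Bigl(\frac1{|z-x|}+\frac1{|z-y|}\Bigr)\dd z .
\]
The first kernel contributes at most $CRh(x)$. For the second, the region $|z-y|<R/(1+h(y))$ contributes at most $CR$. On the rest we use the Cauchy--Schwarz inequality and $\|\nabla u\|_{L^2(B(x,R))}\le2Rg_\delta(x)$. This gives
\begin{equation}\label{eq:asym}
\frac{|u(x)-u(y)|}{\delta+|x-y|}\le C\Bigl(1+h(x)+g_\delta(x)\sqrt{\log(2+2h(y))}\Bigr).
\end{equation}

\proofstep{Step 2: Comparison of trajectories}
We have $\rho\ge0$ and $\rho u\in L^1_{t,x}$. The superposition principle \cite{AC} therefore provides a random integral curve $y_t$ of $u$ whose law at time $t$ is $\rho(t)\dd x$. Let $x_t$ be the trajectory of the measure-preserving DiPerna--Lions flow \cite{DPL} starting at $y_0$. Since $\rho_0=1$, its law is $\dd x$.

By Young's inequality $ab\le a\log a+e^b$,
\[
\iint\rho\log(2+2h)\le\iint\rho\log\rho+\iint(2+2h)<\infty .
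\]
Integrate \eqref{eq:asym} along the two curves and apply the Cauchy--Schwarz inequality. We obtain
\[
\EE\log\Bigl(1+\frac{|x_t-y_t|}\delta\Bigr)\le C+C\sqrt{\log(1/\delta)},
\]
with $C$ independent of $\delta$. Divide by $\log(1/\delta)$ and let $\delta\to0$. Fatou's lemma shows that $x_t=y_t$ almost surely, so $\rho(t)=1$.

Thus $u\in L^\infty_tL^2\cap L^2_tH^1$ solves the planar homogeneous equations with datum $u_0$. Such solutions are unique \cite{LP}.
\end{proof}

\end{document}
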